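\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frakL}{\mathfrak{L}}
\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
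\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\tree}[1]{\langle #1\rangle}

\begin{document}

\title{On the integral abelianization of the Johnson kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the abelianization of the Johnson kernel of a surface of large genus with one boundary component, up to one direct summand of order at most two. The torsion subgroup has exponent four. Apart from a few invariant classes, it is built from the quartic forms mod $2$ and from the degree three part of the free Lie ring mod $2$. The upper bounds come from a calculus of graphs. The lower bounds come from two traces of the fourth Johnson homomorphism, and from an invariant with values in $K_2$ of a truncated polynomial ring.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ whose boundary is a single circle. Let $\calM$ be its mapping class group, and let $\omega$ be the intersection form on $H:=H_1(\Sigma;\Z)$. The action of $\calM$ on the nilpotent quotients of $\pi_1(\Sigma)$ gives the Johnson filtration $(\calM[k])_k$ and the Johnson homomorphisms $\tau_k$. The first two terms are the \emph{Torelli group} $\calI$ and the \emph{Johnson kernel} $\calK$. Johnson proved that separating twists generate $\calK$ and that $\tau_1$ identifies $\calI/\calK$ with $V:=\Lambda^3H$. He also computed $\calI_{\ab}$, torsion included \cite{Jo80,Jo85a,Jo85b}. This paper is about the next case, namely $\calK_{\ab}=\calK/\calK'$.

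The rank of $\calK_{\ab}$ is known. For closed surfaces it was shown to be finite by Dimca and Papadima \cite{DP}, and it was computed by Dimca, Hain and Papadima \cite{DHP} and by Morita, Sakasai and Suzuki \cite{MSS}. The bordered case is due to Faes and Massuyeau \cite{FM}. Ershov and He \cite{EH} proved that $\calK_{\ab}$ is finitely generated in large genus.

Much less is known about the torsion (see the survey \cite{Kuno}). Nozaki, Sato and Suzuki \cite{NSS} discovered that it is non-trivial in the closed case. Faes and Massuyeau \cite{FM} then constructed an explicit torsion class $\varphi$, detected it by a reduction $R$ of $\tau_4$, and deduced that there are at least $2^{\frac83(g^3-g)}$ torsion elements. They put forward the problem of computing the whole torsion subgroup. They also left open whether the fourth term $\Gamma_4\calI$ of the lower central series lies in $\calK'$. We solve their problem in large genus, up to a factor two.\\

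\noindent\textbf{Theorem A.} \emph{There is an $\varepsilon\in\{0,1\}$ such that, for all sufficiently large $g$ and with $n:=2g$,
$$\calK_{\ab}\ \simeq\ \Z^{r}\oplus\Z_4^{\,s}\oplus\Z_2^{\,t+\varepsilon},\qquad s=\frac{n^3-n}{3}+1,\qquad t=\binom{n+3}{4}-s,$$
where $r=1+\frac{n^2(n^2-1)}{12}+\frac{n(n^2-1)(n^2-4)}{20}-\binom{n+2}{3}$.}\\

Theorem A follows from an equivariant statement. Set $\bar H:=H\otimes\Z_2$, let $\frakL$ be the free Lie ring on $H$, and define $\Pf:S^4\bar H\to\Z_2$ by
$$\Pf(xyzw):=\omega(x,y)\omega(z,w)+\omega(x,z)\omega(y,w)+\omega(x,w)\omega(y,z).$$

\noindent\textbf{Theorem B.} \emph{Let $g$ be sufficiently large, let $T$ be the torsion subgroup of $\calK_{\ab}$, and let $T[2]\subset T$ be the subgroup killed by $2$. Then $4T=0$, $\Gamma_5\calI\subset\calK'$ and $T[2]=\Gamma_4\calI\cdot\calK'/\calK'$. There are exact sequences of $\Sp(H)$-modules
$$0\to\Z_2\longrightarrow T/T[2]\stackrel{R}{\longrightarrow}\frakL_3\otimes\Z_2\to0,$$
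$$0\to\Z_2^{1+\varepsilon}\longrightarrow T[2]\longrightarrow S^4\bar H\stackrel{\Pf}{\longrightarrow}\Z_2\to0 .$$}

In particular $\Gamma_4\calI\not\subset\calK'$, the class $\varphi$ has order four, and $R$ misses most of the torsion. We shall also find torsion classes that are represented by elements of $\calM[5]$ on which the core $d$ of the Casson invariant vanishes.

The result has two limitations. We do not determine $\varepsilon$: it equals $1$ if and only if the explicit element $\zeta$ of \eqref{eq:zeta} is non-zero. Our bound on the genus is not explicit, because it comes from a noetherianity theorem.

Here is a summary of the proof. We filter $\calK_{\ab}$ by the lower central series of $\calI$. The piece of degree two is torsion-free by work of Faes, Massuyeau and Sato \cite{FMS}. In \S\ref{sec:module} we encode the higher pieces by trivalent graphs. The use of spare handles to realize the edges of a graph goes back to Kontsevich and is central in \cite{CKV}; the difficulty here is to control the $2$-torsion caused by symmetries. We bound the torsion in degree three in \S\ref{sec:three}, and construct three invariants in \S\ref{sec:invariants}. Two of them are reductions of a trace of the kind studied by Morita \cite{Mor93}, Enomoto and Satoh \cite{ES} and Conant \cite{Conant}. The third lifts the Magnus representation to a Steinberg group, in the spirit of the congruence kernels of \cite{BMS}. Degrees four and five are treated in \S\ref{sec:four}. In \S\ref{sec:proofs} we show that doubling embeds the torsion of degree three into degree four. Detecting torsion one degree higher is an idea of \cite{NSS}, and our argument starts from a computation made in \cite{FM}.

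\section{The abelianized Johnson kernel as a module}\label{sec:module}

We fix notation, pass to infinite genus, and set up the graph calculus.

\subsection{Tree diagrams}\label{subsec:trees}

As in \cite[\S2.1]{FM}, $\calT_k$ is the group of $H$-colored trees with $k$ trivalent vertices, modulo AS, IHX and multilinearity. The target of $\tau_k$ is denoted by $\sD_k$. We write $\tree{P|Q}$ for the tree obtained by joining the roots of two Lie monomials. This pairing is symmetric, and $\tree{[P,Q]|R}=\tree{P|[Q,R]}$. We set
$$Y(x,y,z):=\tree{x|[y,z]},\qquad (xy|zw):=\tree{[x,y]|[z,w]},$$
$$\tree{P|x_1\cdots x_k|Q}:=\tree{P|[x_1,[\dots,[x_k,Q]]]}.$$
To compute a bracket $[S,S']$, one writes $S=\tree{x|P}$ for each leaf $x$ of $S$, replaces one leaf $y$ of $S'$ by $\omega(x,y)P$, and sums. In degree at least two, a tree containing $[x,x]$ with $x\in H$ vanishes by IHX. So the $Y(x,y,z)$ may be regarded as elements of $V$.

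We need the following facts, due to Levine and to Conant, Schneiderman and Teichner (see \cite[\S2.1]{FM}).
\begin{itemize}
\item We have $\calT_2\subset\sD_2$ and $\calT_4\subset\sD_4$. The group $\sD_2$ is generated by $\calT_2$ and the \emph{half-trees} $h(x,y):=\frac12(xy|xy)$.
\item The kernel of $\calT_3\to\sD_3$ is $\Tors\calT_3$. It is isomorphic to $\Lambda^2\bar H\otimes\bar H$, with $(y\wedge u)\otimes z$ corresponding to $\tree{z|[[y,u],[y,u]]}$.
\end{itemize}
Moreover $[\sD_2,\sD_2]\subset\calT_4$ by \cite[\S2.4]{FM}.

Let $W\subset H$ be a symplectic summand with basis $(a_i,b_i)_i$, and set $\omega_W:=\sum a_i\wedge b_i$. Up to a sign convention, $\tau_2$ sends the twist along a separating curve that cuts off $W$ to
$$t_W:=\sum_i h(a_i,b_i)+\sum_{i<j}(a_ib_i|a_jb_j).$$

\subsection{The graded module}

Set $A:=\calK_{\ab}$, let $J$ be the augmentation ideal of $\Z[V]$, and set $A_k:=J^kA/J^{k+1}A$. Then $\bigoplus_kA_k$ is a graded module over the symmetric algebra $S(V)$, with a compatible action of $\Sp(H)$.

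\begin{theorem}\label{th:known}
\emph{(i)} \emph{(Ershov--He \cite{EH})} For $g\geq12$, the group $\calI/\calK'$ is nilpotent.\\
\emph{(ii)} \emph{(Faes--Massuyeau--Sato \cite{FMS})} For $g\geq3$, we have $[\calI,\calK]=\Gamma_3\calI$, and $\Gamma_2\calI/\Gamma_3\calI$ is torsion-free.
\end{theorem}

Hence $J^kA=\Gamma_{k+2}\calI\cdot\calK'/\calK'$ for $k\geq1$.

\begin{lemma}\label{lem:A0}
The map $(\tau_2,d)$ embeds $A_0=\calK/\Gamma_3\calI$ into $\sD_2\oplus\Z$.
\end{lemma}

\begin{proof}
Let $f\in\calK$ satisfy $\tau_2(f)=0$ and $d(f)=0$. Embed $\Sigma$ in a Heegaard surface of $S^3$, of any genus, and reglue by $f$. By Morita \cite{Mor89,Mor91}, the Casson invariant of the result is a linear function of $(\tau_2(f),d(f))$, so it vanishes. Reducing mod $2$, all Birman--Craggs homomorphisms vanish on $f$. Thus $f\in\Gamma_2\calI$ by \cite{Jo85b}. On $\Gamma_2\calI/\Gamma_3\calI$ the map $(\tau_2,d)$ is rationally injective \cite{Mor91,Hain}, hence injective.
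\end{proof}

\subsection{Stabilization}\label{subsec:stab}

Fix $k\geq1$. As the genus varies, the groups $A_k$ form an FI-module, the symmetric groups acting by permuting handles. It is finitely generated, because $A_k$ is a quotient of $V^{\otimes(k+2)}$. By noetherianity \cite{CEFN}, the submodule of elements killed by stabilization is finitely generated, so it vanishes for large $g$. Hence, \emph{for large $g$, the group $A_k$ injects into its direct limit over the genus}.

Until \S\ref{subsec:B} we work in this limit, so that $H$ has infinite rank. An element of $A_0$ killed by $\tau_2$ is $\Sp$-invariant by Lemma \ref{lem:A0}. It can therefore be moved off any $v\in V$, and so it is annihilated by $V$. Thus we may write $v\cdot S\in A_1$ for $S\in\tau_2(\calK)$.

A separating twist commutes with the mapping classes supported on either side of its curve. It also commutes with the bounding pair maps that push the inner side along a loop. This gives
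\begin{equation}\label{eq:twist}
v\cdot t_W=0\qquad\text{for all } v\in\Lambda^3W+\Lambda^3W^\perp+\omega_W\wedge W^\perp .
\end{equation}

Let $\frakm_2:=[V,V]\subset\calT_2$. Let $\frakb=\bigoplus_k\frakb_k$ be the quotient of $S(V)\otimes\frakm_2$ by the $S(V)$-submodule generated by the Jacobi relations $u\cdot[v,w]+v\cdot[w,u]+w\cdot[u,v]$. There are equivariant surjections $\frakb_k\to A_k$ for $k\geq1$. The bracket defines a map $\tau_3:\frakb_1\to\calT_3$, which lifts the Johnson homomorphism $A_1\to\sD_3$.

\subsection{Diagrams}\label{subsec:diagrams}

Given a symplectic basis $(a_j,b_j)_j$, the vectors $\pm a_j,\pm b_j$ are called \emph{letters}, and the planes they span for fixed $j$ are called \emph{handles}. The module $\frakb$ is graded by \emph{weights}, where $a_j$ and $b_j$ have opposite weights. We write weights as sums of basis vectors, and the \emph{size} of a weight is the number of terms left after cancellation. The module $A$ has no such grading.

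A \emph{label} is a pair $i=(p_i,q_i)$ of letters with $\omega(p_i,q_i)=1$, up to a simultaneous sign. Its opposite is $-i:=(q_i,-p_i)$. Labels that occur together are taken from distinct handles. A monomial of $H^{\otimes n}$ is \emph{generic} if, for some symplectic basis, its factors are letters that are distinct up to sign.

A \emph{diagram} is a list of \emph{nodes} $v_1,\dots,v_{k+2}$ of the form $Y(\cdot,\cdot,\cdot)$, in which some entries are paired off into labels. The other entries are orthogonal to these labels and are called \emph{legs}. We view a diagram as a graph with one edge for each label. It is \emph{generic} if its entries form a generic monomial and its legs are pairwise orthogonal. Its \emph{values} are the elements
$$e_{ij}:=\Big(\prod_{l\neq i,j}v_l\Big)\cdot[v_i,v_j]\in\frakb_k,\qquad\text{which satisfy}\quad e_{ij}=-e_{ji},\quad e_{ij}+e_{jl}=e_{il}.$$
We often identify a diagram with one of its values. The following rules hold for generic diagrams with at least three nodes.

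\emph{(D1)} If $v_i$ and $v_j$ are not adjacent, then $e_{ij}=0$. So disconnected diagrams vanish. If $v_i$ has a single neighbor $v_j$, then every value is $0$ or $\pm e_{ij}$.

\emph{(D2)} Changing a label changes a value by a combination of generic diagrams in which that edge is \emph{cut} into two legs. Indeed,
\begin{equation}\label{eq:relabel}
p_i\otimes q_i-p_j\otimes q_j=(p_i+p_j)\otimes(q_i-q_j)+p_i\otimes q_j-p_j\otimes q_i .
\end{equation}

\emph{(D3)} If $v_i$ and $v_j$ are joined by a single edge and carry no loop, then the IHX relation along this edge holds for $e_{ij}$.

\emph{(D4)} Loops can be removed. To see this, set $\pi_c(y,z):=(yp_c|zq_c)$. For $y\perp z$ we have
\begin{equation}\label{eq:pi}
[Y(y,p_c,p_d),Y(z,q_c,q_d)]=(\pi_c+\pi_d)(y,z),\qquad (yz|p_cq_c)=(\pi_c+\pi_{-c})(y,z).
\end{equation}
So the bracket of a looped node with its neighbor is a combination of brackets of nodes joined by a double edge, and (D1) applies.

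Let $M_k(n)\subset\frakb_k$ be generated by the generic diagrams with $n$ fixed legs, the labels ranging over an infinite set of handles. Now write $H=H_0\oplus H'$, where $H_0$ is spanned by finitely many handles. Let $N_n\subset\frakb_k$ be generated by the diagrams with labels in $H'$ and with at most $n$ legs, all in $H_0$. For $n=3(k+2)$, this group contains every element supported in $H_0$.

\begin{lemma}\label{lem:generic}
\emph{(1)} Generic monomials span $H^{\otimes n}$.\\
\emph{(2)} Coloring the legs defines a surjection $H_0^{\otimes n}\otimes_{\frakS_n}M_k(n)\to N_n/N_{n-2}$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n\in H_0$. Choose new labels in $H'$, one for each $j$ and one for each pair $j<l$, and set
$$y_j:=x_j+p_j-\sum_{l>j}\omega(x_j,x_l)\,p_{jl}+\sum_{l<j}q_{lj}.$$
The $y_j$ are pairwise orthogonal and belong to a symplectic basis. Each new letter occurs in at most one of them. Expanding $y_1\otimes\cdots\otimes y_n$ proves (1), by induction on the number of factors that lie in $H_0$.

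For (2), take a relation in $M_k(n)$ and color its legs by the $y_j$. Then extract the component of weight zero in the new handles. This consists of the same expression colored by the $x_j$, plus terms in which the new letters pair off into further edges. The latter terms lie in $N_{n-2}$.
\end{proof}

\section{The torsion in degree three}\label{sec:three}

We first compute the groups $M(n):=M_1(n)$. We deduce a bound on $\Tors\frakb_1$, and then we impose the relations \eqref{eq:twist}.

\subsection{Generic diagrams with three nodes}

Let $\calT(n)\subset\calT_3$ be spanned by the trees whose leaves are the $n$ legs and the letters of $(5-n)/2$ labels. For a word $w$ in three legs, set $(w)_i:=\tree{p_i|w|q_i}$. Then $(w)_{-i}=(\bar w)_i$, where $\bar w$ is the reversed word. Up to this identification, the $(w)_i$ form a basis of $\calT(3)$.

\begin{proposition}\label{prop:M}
We have $M(n)=0$ for $n>5$, and $\tau_3:M(n)\to\calT(n)$ is injective for $n=1,3,5$. It is onto for $n=5$. For $n=3$, its image consists of the combinations of the $(w)_i$ whose coefficients sum to zero.
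\end{proposition}

\begin{proof}
For $n>5$ the diagrams are disconnected. For $n=5$ the only connected graph is a path. Its value is independent of the labels by (D2), and IHX holds along both edges by (D1) and (D3). This gives an inverse to $\tau_3$.

\emph{The case $n=3$.} By (D4), (D1) and (D3), triangles generate $M(3)$. Their values are, up to sign,
$$\delta(xyz;i,j):=Y(x,p_i,q_j)\cdot\tree{p_j|yz|q_i},\qquad\text{and}\quad\tau_3\,\delta(xyz;i,j)=(xyz)_i-(yzx)_j .$$
Since $\delta(xzy;-j,-i)=-\delta(xyz;i,j)$, the three rotations of $xyz$ suffice. The Jacobi relation reads
$$\delta(xyz;i,j)+\delta(yzx;j,l)+\delta(zxy;l,i)=0.$$
So $\delta$ is an $M(3)$-valued $1$-cocycle on the following complex. Its vertices are the pairs (rotation, label), and its simplices are the sets of vertices with distinct rotations and distinct handles. This complex is simply connected: any finite subcomplex is pushed into a triangle by replacing the labels of each rotation, in turn, by an unused one. Hence $\delta$ is a coboundary, and a primitive of $\delta$ is a left inverse of $\tau_3$.

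\emph{The case $n=1$.} Let $x$ be the leg. The only connected graph without loops is a triangle with a doubled side. So $M(1)$ is generated by the elements
$$X(b;c,d):=Y(p_b,p_c,p_d)\cdot(xq_b|q_cq_d).$$
They are symmetric in $c,d$, and their cyclic sum vanishes by IHX. For a combination $\pi$ of the $\pi_c$ whose coefficients have even sum, set
$$Z(a,b;\pi):=Y(x,q_a,q_b)\cdot\pi(p_b,p_a),\qquad Z'(c;\pi):=Y(p_c,q_c,p_e)\cdot\pi(q_e,x).$$
The second element does not depend on $e$, by (D2). We have
\begin{align}
Z(a,b;\pi_c+\pi_d)&=X(a;-c,-d)+X(b;c,d),\label{eq:J1}\\
Z(a,b;\pi_c+\pi_{-c})&=Z'(c;\pi_a+\pi_b),\label{eq:J2}\\
Z'(c;\pi_a+\pi_{-a})&=-Z'(a;\pi_c+\pi_{-c}).\label{eq:J3}
\end{align}
By \eqref{eq:pi}, these are the Jacobi relations for the respective triples
\begin{gather*}
Y(x,q_a,q_b),\ Y(p_b,p_c,p_d),\ Y(p_a,q_c,q_d);\\
Y(x,q_a,q_b),\ Y(p_c,q_c,p_e),\ Y(q_e,p_b,p_a);\\
Y(p_c,q_c,p_e),\ Y(p_a,q_a,p_{e'}),\ Y(q_e,x,q_{e'}).
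\end{gather*}

Let $f:M(1)\to\Q/\Z$ be a homomorphism. It suffices to show that $f$ factors through $\tau_3$ on the span of any finite set of generators. So we may use auxiliary labels and then discard them. As $\Q/\Z$ is divisible, $\pi\mapsto f(Z(a,b;\pi))$ extends to all combinations $\pi$. Hence \eqref{eq:J1}, with an auxiliary label $a$, gives
$$f(X(b;c,d))=u(b,c)+u(b,d)+v(c,d)$$
for some functions $u$ and $v$, with $v$ symmetric.

Set $s(b,c):=u(b,c)+u(c,b)+v(b,c)$. The cyclic relation says that $s(b,c)+s(c,d)+s(d,b)=0$. Taking $d$ auxiliary, we find $s(b,c)=\sigma(b)+\sigma(c)+s_0$ with $2\sigma=0$ and $3s_0=0$. Adding $\sigma(b)$ to $u(b,c)$ does not change $f$, so we may assume that $s=s_0$.

By \eqref{eq:J1} again, $v(c,d)+v(-c,-d)=\gamma(c)+\gamma(d)$ for some function $\gamma$. The left-hand side is unchanged when both labels are reversed. So $\gamma(c)-\gamma(-c)$ is a constant $t_0$ with $2t_0=0$. Now \eqref{eq:J1} and \eqref{eq:J2} give, by linearity in $\pi$,
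$$f(Z'(c;\pi_a+\pi_{-a}))=\gamma(c)+\gamma(-c)+\sum_{\pm,\pm}u(\pm a,\pm c).$$
Substituting this in \eqref{eq:J3} yields $4s_0=t_0$. Therefore $s_0=t_0=0$.

Choose $\beta$ with $\beta(c)+\beta(-c)=\gamma(c)$. Add $\beta(c)$ to $u(b,c)$, and subtract $\beta(c)+\beta(d)$ from $v(c,d)$. This makes $\gamma=0$, and we are left with
\begin{gather}
f(X(b;c,d))=u(b,c)+u(b,d)-u(c,d)-u(d,c),\label{eq:f}\\
u(c,d)+u(d,c)+u(-c,-d)+u(-d,-c)=0.\label{eq:Klein}
\end{gather}
On the other hand, set $U(b,c):=\tree{x|[q_b,[q_c,[p_b,p_c]]]}$. Then
$$U(c,d)+U(d,c)=\tree{x|[[q_c,q_d],[p_c,p_d]]}.$$
It follows that $U$ satisfies \eqref{eq:Klein}, and that $\tau_3X(b;c,d)$ is the right-hand side of \eqref{eq:f} with $U$ in place of $u$. For a fixed pair of handles, the eight trees $U$ span the corresponding summand of $\calT(1)$, which is free of rank $6$. The two relations \eqref{eq:Klein} also define a free quotient of $\Z^8$ of rank $6$, so there are no other relations. Hence $U\mapsto u$ defines a homomorphism, through which $f$ factors.
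\end{proof}

The constant function $u=1\in\Z_4$ satisfies \eqref{eq:Klein}. It therefore defines an equivariant map
$$\Phi:\calT_3\longrightarrow H\otimes\Z_4,$$
obtained by summing over all the ways to choose one leaf and to contract the four others in pairs with $\omega$. By \eqref{eq:f} and Lemma \ref{lem:generic}(1), we have $\Phi\circ\tau_3=0$ on $\frakb_1$. The constant function takes the value $2$ on $[[q_c,q_d],[p_c,p_d]]$. It vanishes on $[[p_c,q_c],[p_d,q_d]]$, which expands into four terms of equal value. Checking on generic monomials, we obtain
\begin{equation}\label{eq:Phi}
\Phi\big((y\wedge u)\otimes z\big)=2\,\omega(y,u)\,z\qquad\text{on }\Tors\calT_3 .
\end{equation}

\subsection{The torsion of $\frakb_1$}

Let $y,u,z$ be letters from distinct handles. We denote by $\phi(y,u;z)\in\frakb_1$ the value of a path diagram whose tree is $\tree{z|[[y,u],[y,u]]}$. Let $K$ be the kernel of $\tau_3:\frakb_1\to\calT_3$, and let $\Lambda^2_0\bar H$ be the kernel of $\omega$ on $\Lambda^2\bar H$.

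\begin{proposition}\label{prop:b1}
\emph{(1)} The group $K$ is killed by $2$, and its weights have the form $2y+z$ for letters $y,z$. The $\Sp$-orbit of
$$o:=\phi(y,p+q;z)-\phi(y,p;z)-\phi(y,q;z),$$
where $(p,q)$ is a label, generates a subgroup of index at most $2$ in $K$.\\
\emph{(2)} The group $\Tors\frakb_1$ is killed by $2$, and $\Tors\frakb_1/K=\Lambda^2_0\bar H\otimes\bar H$.
\end{proposition}

\begin{proof}
(1) Filter by the $N_n$, and grade $\calT_3$ by the number of leaves in $H_0$. By Lemma \ref{lem:generic}, the kernel of $\tau_3$ on $N_n/N_{n-2}$ is a quotient of the kernel of
$$H_0^{\otimes n}\otimes_{\frakS_n}M(n)\longrightarrow H_0^{\otimes n}\otimes_{\frakS_n}\calT(n).$$
By Proposition \ref{prop:M}, the latter kernel vanishes for $n\neq3$. For $n=3$, the $\frakS_3$-module $\calT(3)$ is free and $\calT(3)/M(3)=\Z$. So the kernel is
$$H_1(\frakS_3;H_0^{\otimes3})\simeq\bar H_0\otimes\bar H_0 .$$
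Here $y\otimes z$ corresponds to the element $(yzy')_i-(yzy')_{-i}$ of $M(3)$, specialized at $y'=y$. This element is $\tree{p|yzy'|q}+\tree{q|yzy'|p}$, so its specialization is $o$ when $y,z$ are letters from distinct handles. Such tensors $y\otimes z$ generate the kernel of $\omega$ on $\bar H_0\otimes\bar H_0$, which has index $2$. Letting $H_0$ grow proves (1).

(2) By \eqref{eq:Phi}, the image of $\Tors\frakb_1$ in $\calT_3$ lies in $\Lambda^2_0\bar H\otimes\bar H$. By (1), $\tau_3$ is injective in weights of size $5$, so $\phi(y,u;z)$ has order $2$. The same holds for its weight components in any basis. One component of $\phi(p_1+p_2,u;q_1-q_2)$ maps to $(p_1\wedge u)\otimes q_1$. The orbits of this element and of $(y\wedge u)\otimes z$ span $\Lambda^2_0\bar H\otimes\bar H$.
\end{proof}

In particular, $\frakb_1$ has no torsion in a weight that involves three distinct handles with odd multiplicity. In such a weight, an element is determined by its image in $\sD_3$.

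\subsection{The relations given by twists}

Let $W=\langle a,b\rangle$ and $W_1=\langle y,y^*\rangle$ be distinct handles, with $\omega(a,b)=\omega(y,y^*)=1$. Set $v:=y\wedge y^*\wedge a$. By \eqref{eq:twist}, $v$ kills $t_{W_1}$ and $t_{W\oplus W_1}$. Hence
$$v\cdot t_W=-v\cdot(yy^*|ab).$$
Let $u$ be a primitive vector orthogonal to $W\oplus W_1$. Apply the last identity with $y^*+u$ in place of $y^*$, and subtract. Since $(y\wedge u\wedge a)\cdot(yu|ab)=\phi(y,u;a)$, we obtain in $A_1$
\begin{equation}\label{eq:key}
(y\wedge u\wedge a)\cdot t_W=\phi(y,u;a)-(y\wedge u\wedge a)\cdot(yy^*|ab)-(y\wedge y^*\wedge a)\cdot(yu|ab).
\end{equation}

\begin{proposition}\label{prop:A1}
The group $\Tors A_1$ is killed by $2$. It has an invariant subgroup $A_1^\circ$ of order at most $2$, and there is an equivariant surjection
$$\frakL_3\otimes\Z_2\longrightarrow\Tors A_1/A_1^\circ,\qquad[[y,u],z]\longmapsto\phi(y,u;z).$$
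\end{proposition}

\begin{proof}
The kernel of $\frakb_1\to\sD_3$ is $\Tors\frakb_1$, and this map factors through $A_1$. So $\Tors A_1$ is the image of $\Tors\frakb_1$. Let $A_1^\circ$ be the image of $K$. By \eqref{eq:key}, $\phi(y,u;a)$ is additive in $u$ in $A_1$. Thus $o$ maps to $0$, and $|A_1^\circ|\leq2$.

Next, let $W_1,W_2,W_3$ be the first three handles and let $v:=a_1\wedge a_2\wedge a_3$. By \eqref{eq:twist},
$$0=v\cdot t_{W_1\oplus W_2\oplus W_3}=\sum_iv\cdot t_{W_i}+\sum_{i<j}v\cdot(a_ib_i|a_jb_j).$$
By \eqref{eq:key}, the right-hand side is the cyclic sum of $\phi(a_1,a_2;a_3)$ plus the image of an element of $\frakb_1$ of weight $a_1+a_2+a_3$. That element maps to $0$ in $\sD_3$, so it is zero. Hence the cyclic sum vanishes in $A_1$.

Finally, $\frakL_3\otimes\Z_2$ is the cokernel of the cyclic sum $\Lambda^3\bar H\to\Lambda^2\bar H\otimes\bar H$. Composing the latter with $\omega\otimes\operatorname{id}$ gives the contraction $\Lambda^3\bar H\to\bar H$. This contraction is onto, and by \eqref{eq:relabel} its kernel is spanned by the orbit of $v$. So $\frakL_3\otimes\Z_2$ is the quotient of $\Lambda^2_0\bar H\otimes\bar H$ by the orbit of the cyclic sum of $v$.
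\end{proof}

The next lemma will supply the relations in degree four that do not hold in $\frakb_2$.

\begin{lemma}\label{lem:k}
Take letters $x,y,z,w$ and a label $i$ from distinct handles. Then $k:=h(x,y)+\pi_i(x,y)$ belongs to $\tau_2(\calK)$. Let $v\in V$ be the monomial that replaces $y$ by $[z,w]$. Then $v\cdot k$ is the image of
$$S+S'+\phi(z,w;x),$$
where $S\in M(3)$ satisfies $\tau_3S=[v,\pi_i(x,y)]$, and $S'\in\frakb_1$ has weight $2x+y+z+w$. The same holds with the roles of $x$ and $y$ exchanged.
\end{lemma}

\begin{proof}
Let $x^*$ and $y^*$ be the letters dual to $x$ and $y$. Set $W:=\langle x,x^*\rangle$ and $W':=\langle x,x^*+y\rangle$. Then $t_{W'}-t_W=h(x,y)+(xx^*|xy)$. By \eqref{eq:pi}, this differs from $k$ by an element of $\frakm_2$ of weight $x+y$.

We have $v=\pm y^*\wedge z\wedge w$, so $v\cdot t_W=0$. One of the vectors $y^*\pm x$ is orthogonal to $W'$, so $v\cdot t_{W'}=\pm(z\wedge w\wedge x)\cdot t_{W'}$. By \eqref{eq:key}, the latter is $\phi(z,w;x)$ plus terms of weights $x+z+w$ and $2x+y+z+w$. The total term of weight $x+z+w$ is determined by its image in $\sD_3$, so it equals $S$. For the last assertion, note that $\pi_i(x,y)=-\pi_{-i}(y,x)$ and that $2\pi_i(x,y)\in\frakm_2$.
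\end{proof}

\section{Three invariants in degree four}\label{sec:invariants}

We now construct homomorphisms $\kappa$, $\vartheta$ and $\nu$ on $A_2=\Gamma_4\calI\cdot\calK'/\Gamma_5\calI\cdot\calK'$. In this section, elements of $H^{\otimes4}$ are written as words.

\subsection{The trace $\kappa$}

Let $\sW$ be the quotient of $H^{\otimes4}$ by the elements $w+\bar w$. Given two leaves $x,y$ of a tree of degree four, we can write the tree as $\tree{x|w|y}$ with $w\in H^{\otimes4}$. Summing $\omega(x,y)\,w$ over the unordered pairs of leaves defines $\Tr:\calT_4\to\sW$. In degree three, the same construction followed by the projection to $S^3H$ is half of Morita's trace $\Tr_3$. Let $\sR\subset\sW$ be generated by the elements
$$\rho_1:=xyzw-zwxy,\qquad\rho_2:=x[[y,z],w],\qquad yyzz .$$
It contains $H\frakL_3$, $\frakL_3H$ and $\frakL_4$. It also contains $[x,y][z,w]$, which is a sum of two terms $\pm\rho_1$ in $\sW$. Set $\partial(xyzw):=xyzw-yzwx$.

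\begin{lemma}\label{lem:trace}
\emph{(1)} We have $\Tr[\sD_2,\sD_2]\subset\sR$.\\
\emph{(2)} The map $\partial$ induces an embedding of $\mathsf S:=S^4\bar H/\{x^4\mid x\in\bar H\}$ into $\sW/\sR$.\\
\emph{(3)} Let $v\in V$, and let $S\in\calT_3$ satisfy $\Tr_3S=0$. Then $\Tr[v,S]\equiv\partial\{v,S\}$ modulo $\sR$. Here $\{v,S\}\in S^4\bar H$ is the sum, over all ways to contract two leaves of $v$ with two leaves of $S$ separated by all three vertices, of the product of the four remaining leaves.
\end{lemma}

\begin{proof}
(1) Let $S,S'$ be trees. A term of $\Tr[S,S']$ arises by gluing one pair of leaves and contracting another pair. If both contracted leaves lie in the same tree, the term lies in $H\frakL_3+\frakL_3H$. Otherwise it is $\pm uu'$, where $u$ and $u'$ are the words of length two read in $S$ and $S'$. Exchanging the glued pair with the contracted pair gives $\mp u'u$, and the two terms add up to a combination of elements $\rho_1$.

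For a half-tree, we sum over the orbits of its symmetry, which acts freely on the leaves. A term can then be fixed by the exchange. This happens only if both factors are half-trees and the contracted leaves are the mirror images of the glued ones. Such a term is $\pm yyzz$.

(2) We have $\partial(xyzw)=xyzw+xwzy$ in $\sW$. This is symmetric in $y,w$, and modulo $\rho_2$ it is symmetric in $y,z,w$. Modulo $\rho_1$, it changes sign under rotation. So $\frakS_4$ acts on it through a character that is trivial on a transposition. Hence $\partial$ is symmetric and $2\partial=0$. Clearly $\partial(x^4)=0$.

The group $\sW/\sR$ is graded by the monomials in the basis vectors. So it suffices to find, for each monomial other than a fourth power, a map to $\Q/\Z$ that kills $\sR$ but not $\partial$. If some letter occurs exactly once, send a word to $(2k-1)/4$, where $k$ is the position of that letter. For $y^2z^2$, send $yzyz$ to $\frac14$, $zyzy$ to $-\frac14$, $yzzy$ and $zyyz$ to $\frac12$, and the other two words to $0$.

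(3) If one contracted leaf is in $v$ and the other in $S$, the terms pair off into elements $\pm\partial(w)$ as in (1). These vanish mod $\sR$ when $w$ contains a bracket, and the others give $\{v,S\}$. If both leaves are in $v$, the term lies in $\frakL_4$. The remaining terms are obtained by applying the derivation $v$ to an element of the kernel of $H^{\otimes3}\to S^3H$. This kernel is spanned by the $x[y,z]$ and $[y,z]x$, which $v$ sends into $\sR$.
\end{proof}

Morita's trace vanishes on $\tau_3(\calM[3])$ \cite{Mor93}. Hence $\Tr\circ\tau_4$ defines an equivariant homomorphism
$$\kappa:A_2\longrightarrow\mathsf S,$$
whose composition with $\frakb_2\to A_2$ preserves weights.

\subsection{The invariant $\vartheta$}

Fix a symplectic basis, and let $w$ be a word in the basis vectors. If $w$ is a permutation of $a_i,b_i,a_j,b_j$ with $i<j$, and $a_i$ is in position $k$, set
$$\vartheta(w):=(2k-1)/8\in\Q/\Z .$$
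Otherwise set $\vartheta(w):=0$. This defines $\vartheta$ on $\sW$. For all $x,y,z,w\in H$ we have
\begin{equation}\label{eq:theta}
\vartheta(\rho_1)=\tfrac12\Pf(xyzw),\qquad\vartheta(\rho_2)=0,\qquad\vartheta(yyzz)=0,
\end{equation}
as one sees by expanding in the basis. In particular $\vartheta$ is $\Sp$-invariant on $\sR$. Moreover $\vartheta(\partial w)=\frac14$ for every permutation $w$ of $a_i,b_i,a_j,b_j$ with $i\neq j$, and $\vartheta(\partial w)=0$ for the other words in the basis vectors.

\begin{lemma}
The map $\vartheta\circ\Tr\circ\tau_4$ vanishes on $\calK'$.
\end{lemma}

\begin{proof}
It suffices to treat $[t_W,t_{W'}]$. Let $\beta(xy,zw):=\omega(x,z)\omega(y,w)+\omega(x,w)\omega(y,z)$ be the form induced by $\omega$ on $\Lambda^2\bar H$. Then $\Pf(uu')=\omega(u)\omega(u')+\beta(u,u')$ for $u,u'\in\Lambda^2\bar H$. To a tree or half-tree $S$ we associate $\hat S\in\Lambda^2\bar H\otimes\Lambda^2\bar H$ as follows:
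$$(xy|zw)\longmapsto xz\otimes yw+yw\otimes xz+xw\otimes yz+yz\otimes xw,\qquad h(x,y)\longmapsto xy\otimes xy .$$
The first factor records a pair of leaves, and the second records the word read between them. The pairs that are omitted give a bracket or a square, on which $\Pf$ vanishes. By \eqref{eq:theta} and the proof of Lemma \ref{lem:trace}(1), $\vartheta\Tr[S,S']$ is one half of
$$(\beta\otimes\Pf)(\hat S,\hat S')=\beta\big((\operatorname{id}\otimes\omega)\hat S,(\operatorname{id}\otimes\omega)\hat S'\big)+(\beta\otimes\beta)(\hat S,\hat S').$$
Take $S=t_W$ and $S'=t_{W'}$, expanded in symplectic bases of $W$ and $W'$. We have $(\operatorname{id}\otimes\omega)\hat t_W=\omega_W$, so the first term is $\beta(\omega_W,\omega_{W'})$. A tensor $m\otimes m'+m'\otimes m$ pairs trivially with any symmetric tensor. So only the half-trees contribute to the second term, which is also $\beta(\omega_W,\omega_{W'})$. The sum is zero.
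\end{proof}

We denote the resulting homomorphism by $\vartheta:A_2\to\Q/\Z$. It is $\Sp$-invariant on $\ker\kappa$.

\subsection{The invariant $\nu$}\label{subsec:nu}

Set $\Lambda:=\Z[t^{\pm1}]$, $\epsilon:=t-1$ and $\Lambda_m:=\Lambda/\epsilon^m$. We use the following facts; see \cite[Ch.~III]{Weibel} for the first two.
\begin{itemize}
\item We have $SK_1(\Lambda)=0$, and $K_2(\Lambda)\simeq\Z_2^2$ is generated by $\{-1,-1\}$ and $\{t,-1\}$.
\item The map $K_2(\Lambda_m)\to K_2(\Lambda_{m-1})$ is onto. Its kernel is generated by the Dennis--Stein symbols $\langle a,b\rangle$ with $a\in\epsilon^{m-1}\Lambda_m$. These symbols satisfy
$$\langle a,b\rangle=\langle b,a\rangle^{-1},\quad\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\quad\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle .$$
If $b$ is a unit, then $\langle a,b\rangle=\{1-ab,b\}^{\pm1}$. If $ab=0$, then $\langle a,b\rangle^{\pm1}$ is the commutator of $x_{12}(a)$ and $x_{21}(b)$ in the Steinberg group.
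\item The group $K_2(\Lambda_m)$ has order $2\cdot m!$, by \cite{GR} or \cite{AGH}.
\end{itemize}
The relations show that, for $m\geq2$, the above kernel is generated by $\langle\epsilon^{m-1},\epsilon\rangle$. So this symbol has order $m$. For $m=2$ it equals $\langle\epsilon,-1\rangle=\{t,-1\}$, so $K_2(\Lambda)$ injects into $K_2(\Lambda_2)$. Consequently $z:=\langle\epsilon^3,\epsilon\rangle$ has order $4$ in
$$\bar K:=K_2(\Lambda_4)/K_2(\Lambda).$$

Let $P=1+\epsilon^iX+\cdots$ and $Q=1+\epsilon^jX'+\cdots$ be elements of $SL(\Lambda_4)$, with $i,j\geq1$ and $i+j=4$. They commute, and we claim that their lifts to the Steinberg group satisfy
\begin{equation}\label{eq:symbol}
[\tilde P,\tilde Q]=z^{\pm j\operatorname{tr}(XX')} .
\end{equation}
Both sides are bimultiplicative and invariant under conjugation. So we may assume that $P=e_{12}(\epsilon^{i'})$ with $i'\geq i$. The possible $Q$ are generated by the $e_{kl}(\epsilon^{j'})$ with $j'\geq j$ and by their conjugates under $e_{13}$, $e_{32}$ and the $e_{kl}$ with $k,l\geq3$. These conjugating matrices commute with $P$, so we may assume that $Q$ is elementary as well. Then \eqref{eq:symbol} follows from the Steinberg relations and from $\langle\epsilon^{i'},\epsilon^{j'}\rangle=\langle\epsilon^{i'+j'-1},\epsilon\rangle^{j'}$.

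Let $\chi\in H^1(\Sigma;\Z)$ be the coordinate of $a_1$, and let $\star\in\partial\Sigma$. The group $\calI$ acts on the free module $H_1(\Sigma,\star;\Lambda)$, with coefficients twisted by $t^\chi$. Adding the inverse of the determinant as a diagonal entry, we get $\varrho:\calI\to SL(\Lambda)$. Since $SL(\Lambda)=St(\Lambda)/K_2(\Lambda)$, this induces
$$\tilde\varrho:\calI\longrightarrow St(\Lambda_4)/K_2(\Lambda).$$
Fox calculus gives the leading terms, up to overall signs. We have $\varrho(f)=1+\epsilon X(f)+\cdots$, where $X(f)$ sends $y\in H$ to the contraction of $\tau_1(f)(y)\in\Lambda^2H$ with $\chi$. The twist along a curve cutting off $W$ has image $1+\epsilon^2\,u\,\omega(u,-)+\cdots$, where $u$ is the contraction of $\omega_W$ with $\chi$.

For $f\in\Gamma_4\calI\cdot\calK'$ we have $\varrho(f)=1+\epsilon^4M+\cdots$ and $\tilde\varrho(f)\in\bar K$. Let $L(M)$ be the sum of the diagonal entries of $M$ indexed by the $a_i$, and set
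$$\nu(f):=\tilde\varrho(f)\,z^{2L(M)}\in\bar K .$$
This is a homomorphism, and it is trivial on $\Gamma_5\calI$. Consider the commutator of two separating twists, with vectors $u$ and $u'$. Then $\tilde\varrho=z^{2\omega(u,u')^2}$ by \eqref{eq:symbol}, and
$$M=\omega(u,u')\big(u\,\omega(u',-)+u'\,\omega(u,-)\big),\qquad\text{so that}\quad L(M)\equiv\omega(u,u')^2\pmod2 .$$
Hence $\nu$ is trivial on $\calK'$, and it defines $\nu:A_2\to\bar K$.

\section{Degrees four and five}\label{sec:four}

Unless otherwise stated, the diagrams in this section have four nodes, and their values are taken in $A_2$.

\subsection{Diagrams with at least four legs}

A connected generic diagram with at least six legs is a path or a star. Paths vanish by (D1), and stars are combinations of paths by (D3). This holds already in $\frakb_2$. So Lemma \ref{lem:generic}(2) shows that every element of $\frakb_2$ of weight $\lambda$ is a combination of diagrams of weight $\lambda$ with at most four legs, colored by letters. In particular, \emph{$\frakb_2$ vanishes in weights of size at least six}.

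Let $C(x_1,x_2,x_3,x_4)$ be the value $e_{12}$ of the \emph{square}, whose nodes are $v_k=Y(x_k,p_k,q_{k-1})$ for $k\in\Z_4$.

\begin{lemma}\label{lem:four}
A generic diagram with four legs vanishes if some node carries two legs. The generic square is independent of its labels, symmetric in its legs and killed by $2$. Moreover $\kappa(C(x_1,x_2,x_3,x_4))=x_1x_2x_3x_4$.
\end{lemma}

\begin{proof}
Let $u$ be a node with two legs. By (D1), each value has the form $u\cdot S$ with $S\in M(3)$. Say that $S$ has legs $x,z,w$, and that $u$ is attached to $z$. Changing a label in $S$ produces diagrams with six legs. So $u\cdot S$ only depends on the middle letters of the words of $S$.

Take $k$ and $v$ as in Lemma \ref{lem:k}. Then $u\cdot k=0$, because the supports are disjoint, and hence $u\cdot(v\cdot k)=0$. The terms $u\cdot S'$ and $u\cdot\phi(z,w;x)$ have weights of size six. Therefore $u\cdot((xzw)_i-(xwz)_i)=0$. Exchanging $x$ and $w$ gives a second relation, and the two together show that $u\cdot M(3)=0$.

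The square is independent of its labels by (D2). By IHX along the first side and by the first assertion, it is symmetric in $x_1,x_2$. By (D1) we have $e_{23}=-e_{12}$, so it changes sign under rotation. As in Lemma \ref{lem:trace}(2), it is therefore symmetric and killed by $2$. The value of $\kappa$ is given by Lemma \ref{lem:trace}(3).
\end{proof}

The square is the only connected graph with one leg at each node. By multilinearity, Lemma \ref{lem:four} extends to all pairwise orthogonal legs. We deduce the following statement.
\begin{equation}\label{eq:sep}
\parbox{0.84\textwidth}{\emph{Let $\lambda$ be a weight of size four which is not four times a letter. An element of $\frakb_2$ of weight $\lambda$ vanishes in $A_2$ as soon as it is killed by $\kappa$.}}
\end{equation}

\subsection{Diagrams with two legs}

For $u:=Y(s,p_a,p_b)$, set
$$\beta_i(s,t):=u\cdot\big((q_atq_b)_i-(tq_aq_b)_d\big).$$

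\begin{lemma}\label{lem:two}
The generic diagrams with legs $s,t$ are combinations of the $\beta_i(s,t)$. The element $\beta_i(s,t)$ depends only on $s$, $t$ and the handle of $i$. It is symmetric in $s,t$ and killed by $2$, and $\kappa(\beta_i(s,t))=s\,t\,p_iq_i$.
\end{lemma}

\begin{proof}
By (D1) and (D3), we may assume that $s$ and $t$ lie on different nodes. Using $e_{ij}=e_{il}+e_{lj}$, we may also assume that one of these nodes is outside the inner bracket. So, up to exchanging $s$ and $t$, the generators are the elements $u\cdot S$, where $S\in M(3)$ has legs $t,q_a,q_b$. By (D2) and Lemma \ref{lem:four}, they do not depend on $a$ and $b$. Nor do they depend on the label of a word whose middle letter is not $t$.

Apply Lemma \ref{lem:k} with $(x,z,w)=(t,q_a,q_b)$. Again $u\cdot(v\cdot k)=0$. The terms $u\cdot S'$ and $u\cdot\phi$ have weights of size four, different from each other and from the weight $s+t$ of the main term. Since $\kappa$ preserves weights, they vanish by \eqref{eq:sep}. Hence
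$$u\cdot\big((tq_aq_b)_i-(tq_bq_a)_i\big)=0 .$$
So all the words whose middle letter is not $t$ are interchangeable, and the $\beta_i$ generate. Exchanging $a$ and $b$ gives $\beta_{-i}=-\beta_i$.

Next, consider the diagram with nodes
$$v_1=Y(s,p_a,p_b),\quad v_2=Y(t,p_c,p_d),\quad v_3=Y(q_a,q_c,p_i),\quad v_4=Y(q_b,q_d,q_i).$$
We have $[v_4,[v_2,v_3]]=(tq_aq_b)_d-(q_atq_b)_i$, so $e_{23}=-\beta_i(s,t)$. Exchanging $(s,a,b)$ with $(t,c,d)$ gives $e_{13}=-\beta_i(t,s)$. Since $e_{12}=0$, we get $\beta_i(s,t)=\beta_i(t,s)$.

Finally, take $k=h(q_a,q_c)+\pi_i(q_a,q_c)$ and $v:=Y(t,p_c,q_b)=-Y(t,p_{-b},p_c)$. Then
$$[v,\pi_i(q_a,q_c)]=(q_atq_b)_i-(q_aq_bt)_i,\qquad[u,\pi_i(q_a,q_c)]=(q_{-b}sq_c)_i-(sq_{-b}q_c)_i .$$
Expand both sides of $u\cdot(v\cdot k)=v\cdot(u\cdot k)$ by Lemma \ref{lem:k}. The terms of weight other than $s+t$ drop out by \eqref{eq:sep}, as before. What remains is $\beta_i(s,t)=-\beta_i(t,s)$. Therefore $2\beta_i=0$. The value of $\kappa$ is given by Lemma \ref{lem:trace}(3).
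\end{proof}

Thus $\kappa$ is injective on the group generated by the generic diagrams with legs $s,t$. Each term in the trace of such a diagram leaves exactly one edge untouched. So the diagram equals the sum of the $\beta_l(s,t)$ over those edges $l$ whose cutting gives a non-zero square.

\subsection{The structure of $A_2$}

Let $F\subset H^{\otimes4}$ be the kernel of the three complete contractions $H^{\otimes4}\to\Z^3$. By Lemma \ref{lem:generic}(1) and \eqref{eq:relabel}, it is spanned by the generic monomials with at most one dual pair.

Given $m\in F$, choose labels orthogonal to $m$, and define $c(m)$ by linear extension of
$$x_1x_2x_3x_4\longmapsto C(x_1,x_2,x_3,x_4)+\sum_{k\in\Z_4}\omega(x_k,x_{k+1})\,\beta_k(x_{k+2},x_{k+3}).$$
Here $k$ also denotes the label of the side that joins $v_k$ to $v_{k+1}$. On a generic monomial without dual pair, $c$ is the generic square. Suppose that the monomial consists of a label $i$ and two legs $s,t$. By the cutting rule above, $C$ equals $\beta_i(s,t)$ if $p_i$ and $q_i$ are opposite, and $\beta_i(s,t)+\beta_k(s,t)$ if they are adjacent along the side $k$. In both cases $c$ equals $\beta_i(s,t)$. Hence $c$ is independent of all choices, and it defines an equivariant map
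$$c:(F\otimes\Z_2)_{\frakS_4}\longrightarrow A_2,\qquad\text{with }\kappa(c(m))=m\in\mathsf S .$$
On these generators, the congruence $\Tr\tau_4\,c(m)\equiv\partial m$ only uses relations $\rho_1,\rho_2$ whose entries contain at most one dual pair. So \eqref{eq:theta} gives
\begin{equation}\label{eq:thetac}
\vartheta(c(m))=\vartheta(\partial m)\qquad\text{for all }m\in F .
\end{equation}
We set
\begin{equation}\label{eq:zeta}
\zeta:=c(a_1b_1a_2b_2-a_2b_2a_1b_1),\qquad\zeta':=c(a_1b_1a_2b_2+b_1a_1a_2b_2).
\end{equation}
Let $\varepsilon:=1$ if $\zeta\neq0$, and $\varepsilon:=0$ otherwise.

\begin{proposition}\label{prop:A2}
The map $c$ is onto. The elements $\zeta,\zeta'$ are $\Sp$-invariant and generate a subgroup $\Theta\simeq\Z_2^{1+\varepsilon}$. The quotient $A_2/\Theta$ is isomorphic to the kernel of $\Pf:S^4\bar H\to\Z_2$.
\end{proposition}

\begin{proof}
For surjectivity, it remains to treat the generic diagrams without legs. We work modulo the image of $c$, so that labels are irrelevant by (D2). By (D4) we may assume that there is no loop. Then the graph is either a tetrahedron or a square with two doubled sides. The latter is a combination of tetrahedra, by (D1) and (D3). The alternating group acts on the tetrahedron by signs, hence trivially. So $e_{12}=e_{21}$ and $e_{12}=e_{23}=e_{31}$. This gives $2e_{12}=3e_{12}=0$, and $c$ is onto.

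The sequence $0\to F\to H^{\otimes4}\to\Z^3\to0$ is split as a sequence of abelian groups. Reducing mod $2$ and taking homology, we obtain the exact sequence
$$H_1(\frakS_4;\Z_2^3)\longrightarrow(F\otimes\Z_2)_{\frakS_4}\longrightarrow S^4\bar H\stackrel{\Pf}{\longrightarrow}\Z_2\to0 .$$
The first group is $H_1(D;\Z_2)=\Z_2^2$, where the dihedral group $D$ of order $8$ is the stabilizer of a matching. It is generated by the exchange of the two pairs and by a transposition within a pair. These generators give $\zeta$ and $\zeta'$, which are therefore invariant. By \eqref{eq:thetac} we have $\vartheta(\zeta)=0$ and $\vartheta(\zeta')=\frac12$. Hence $\Theta\simeq\Z_2^{1+\varepsilon}$.

We get a surjection $\ker\Pf\to A_2/\Theta$. Using $\kappa$, we see that its kernel consists of fourth powers. These form a simple module, so it remains to prove that $c(a_1^4)\notin\Theta$. The elements of $\Theta$ can be written without the first handle, so $\nu$ is trivial on $\Theta$.

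For the nodes $v_k=Y(a_1,p_k,q_{k-1})$, the matrix $X_k$ of \S\ref{subsec:nu} is, up to an overall sign, the map $p_{k-1}\mapsto p_k$, $q_k\mapsto q_{k-1}$. Set $X':=[X_4,[X_1,X_2]]$. Up to sign, this is the map $p_3\mapsto p_2$, $q_2\mapsto q_3$. So $\operatorname{tr}(X_3X')=\pm2$ and $L([X_3,X'])=0$. By \eqref{eq:symbol}, we get $\nu(c(a_1^4))=z^2\neq1$.
\end{proof}

\subsection{Degree five}

\begin{lemma}\label{lem:A3}
We have $A_3=0$.
\end{lemma}

\begin{proof}
A generic diagram with five nodes has an odd number of legs. Let $u$ be a node with a leg. If $u$ belongs to the inner bracket, we use (D1) and a node not adjacent to $u$ to take it out. So it suffices to show that $u\cdot D=0$, where $D$ is a generic square or an element $\beta_i(s,t)$, and $u$ is attached to at most two legs of $D$.

If $D$ is a square, we may assume by symmetry that $u$ is adjacent to neither $v_1$ nor $v_2$. Then $e_{12}=0$ by (D1). If $D=\beta_i(s,t)$, then in the notation of Lemma \ref{lem:two} we have
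$$u\cdot D=-v_1\cdot\big(u\,v_4\cdot[v_2,v_3]\big).$$
In the inner diagram, $u$ is attached by at most one edge. So this diagram is disconnected, or it has four legs, two of which are on $u$. It vanishes by Lemma \ref{lem:four}.
\end{proof}

\section{Proofs of Theorem A and Theorem B}\label{sec:proofs}

We first derive Theorem A from Theorem B. We then study the doubling map, which completes the proof of Theorem B.

\subsection{Proof of Theorem A}

By Theorem B, the group $T$ is killed by $4$. The $\Z_2$-dimension of $T/T[2]$ is $1+\operatorname{rk}\frakL_3=s$, and that of $T[2]$ is $\binom{n+3}{4}+\varepsilon$. This gives the torsion part. By \cite[\S3]{FM}, the rank of $\calK_{\ab}$ is
$$1+\operatorname{rk}\sD_2+\operatorname{rk}\ker\Tr_3=1+\operatorname{rk}\sD_2+\operatorname{rk}\sD_3-\operatorname{rk}S^3H,$$
where the equality holds because $\Tr_3$ is rationally onto \cite{Mor93}. This number is $r$.

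\subsection{The doubling map}

We are still in infinite genus. Both $\Tors A_1$ and $A_2$ are killed by $2$. So lifting to $JA/J^3A$ and multiplying by $2$ defines an equivariant homomorphism
$$\sd:\Tors A_1\longrightarrow A_2 .$$
We shall use the following observation.
\begin{equation}\label{eq:rigid}
\parbox{0.84\textwidth}{\emph{An equivariant map from $\frakL_3\otimes\Z_2$ to $\mathsf S$, or to $\frakL_3\otimes\Z_2$, is determined by its value on $[[a_1,a_2],a_3]$.}}
\end{equation}
Indeed, modulo the orbit of this element, the source is generated by the brackets of a letter $u$ with the two letters of a label. By \eqref{eq:relabel}, such a class is fixed by the stabilizer of $u$. Its image can then involve no letter other than $u$, so it is zero. For the same reason, neither target contains a non-zero invariant element.

\begin{proposition}\label{prop:double}
We have $A_1^\circ\simeq\Z_2$ and $\Tors A_1/A_1^\circ\simeq\frakL_3\otimes\Z_2$. The map $\sd$ is injective.
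\end{proposition}

\begin{proof}
We recall from \cite[\S4.2]{FM} the element $\varphi=[i,k]\in\calM[4]$, where $i\in\calI$ and $k\in\calK$. Up to sign, $\tau_1(i)=a_1\wedge a_2\wedge a_3$ and $\tau_2(k)=(a_3b_3|a_1a_2)$. So the class of $\varphi$ in $A_1$ is $\phi(a_1,a_2;a_3)$. In terms of the infinitesimal Dehn--Nielsen representation $r^\theta$, it is shown there that
$$\tau_4(\varphi)=[\tau_1(i),r_3^\theta(k)]+[r_2^\theta(i),\tau_2(k)],$$
that $2r_2^\theta(i)\in\calT_2$, and that modulo twice the integral trees
$$2r_3^\theta(k)\equiv\big\langle[a_3,b_3]\,\big|\,[[a_2,a_1],a_1]+[[a_1,a_2],a_2]+[[b_1,a_1],a_2]+[[b_2,a_2],a_1]\big\rangle .$$
Furthermore $\Tr_3r_3^\theta(k)=0$ by \cite[\S3.3]{FM}. Now apply Lemma \ref{lem:trace}. The second bracket contributes nothing. In the first, only the last two trees admit a double contraction with $\tau_1(i)$. We obtain
$$\kappa(\varphi^2)=\{\tau_1(i),2r_3^\theta(k)\}=a_1a_2^2a_3+a_1^2a_2a_3 .$$

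The formula
$$\lambda([[y,u],z]):=(y^2u+yu^2)\,z$$
defines an equivariant map $\frakL_3\otimes\Z_2\to\mathsf S$. It is injective, as one checks on brackets of two or three basis vectors. The map $\kappa\circ\sd$ kills the invariant subgroup $A_1^\circ$. By \eqref{eq:rigid}, its composition with the surjection of Proposition \ref{prop:A1} is $\lambda$. So that surjection is an isomorphism, and $\ker\sd\subset A_1^\circ$.

It remains to show that $\vartheta\circ\sd$ is non-zero on $A_1^\circ$. Assume the contrary, and set $(p,q):=(a_1,b_1)$. For $u\perp p,q$, choose $S_u\in\Tors A_1$ lifting $[[p,u],q]$. Then $\vartheta(\sd S_u)$ is well defined and additive in $u$. The element
$$G(u):=c(u\,p\,u\,q+p\,u\,p\,q)$$
has the same image under $\kappa$ as $\sd S_u$. Since $\vartheta$ is invariant on $\ker\kappa$, the difference $\vartheta(\sd S_u)-\vartheta(G(u))$ takes the same value $\delta$ for all primitive $u$.

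By \eqref{eq:thetac}, $\vartheta(G(u))$ vanishes for $u=a_2$, $a_3$, $b_2$ and $a_2+a_3$, and it equals $\frac12$ for $u=a_2+b_2$. Additivity for the pair $(a_2,a_3)$ gives $\delta=0$. Additivity for the pair $(a_2,b_2)$ then gives $\frac12=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem B}\label{subsec:B}

We return to a finite genus $g$, with homology $H_g$. We take $g\geq12$ so large that $A_1$, $A_2$ and $A_3$ inject into their limits (\S\ref{subsec:stab}). Then $A_3=0$ by Lemma \ref{lem:A3}. Since $\calI/\calK'$ is nilpotent, we get $J^3A=0$. This means that $\Gamma_5\calI\subset\calK'$.

An element coming from genus $g$ is fixed by the symplectic group of the remaining handles. So its image in $\frakL_3\otimes\Z_2$, or in $S^4\bar H$, only involves $H_g$. Conversely, $A_1^\circ$ and $\Theta$ come from some finite genus. The parts of $\frakL_3\otimes\Z_2$ and of $\ker\Pf$ supported on $H_g$ are generated by finitely many elements up to permutation of handles, and this list is independent of $g$. Lifts of these elements can be moved into genus $g$ once $g$ is large. Hence Propositions \ref{prop:A2} and \ref{prop:double} hold in every sufficiently large genus.

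By Lemma \ref{lem:A0}, the group $A_0$ is torsion-free. Therefore $T$ is an extension of $\Tors A_1$ by $A_2=J^2A$, and $4T=0$. Since $\sd$ is injective, we have $T[2]=A_2$. The two propositions now give the two exact sequences.

It remains to identify the map $T/T[2]\to\frakL_3\otimes\Z_2$ with $R$. On $\calM[4]$, the map $R$ is an equivariant homomorphism to $\frakL_3\otimes\Z_2$ which is compatible with stabilization. It vanishes on $\Gamma_4\calI\cdot\calK'$, and $R(\varphi)=[[a_1,a_2],a_3]$; see \cite[\S2.4 and \S4]{FM}. It kills $A_1^\circ$ by invariance, and we conclude by \eqref{eq:rigid}.

\subsection{Complements}

The action of $\calK$ on $\pi_1(\Sigma)/\Gamma_6\pi_1(\Sigma)$ and the invariant $d$ do not suffice to detect $\calK_{\ab}$.

\begin{proposition}
For large $g$, the subgroup $\calM[5]\cap\ker d$ is not contained in $\calK'$. Its image in $\calK_{\ab}$ contains the classes $c(x^4)$, which generate a group of order at least $2^{2g}$.
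\end{proposition}

\begin{proof}
The fourfold commutator that represents $c(x^4)$ lies in $\ker d$. Its image under $\tau_4$ is
$$\tree{q_2|x^4|p_2}-\tree{q_3|x^4|p_3}.$$
By \eqref{eq:relabel}, this is a combination of trees $\tree{u|x^4|u'}$ with pairwise orthogonal leaves. Such a tree is the bracket of $\tree{u|xx|p}$ and $\tree{q|xx|u'}$, for a new label $(p,q)$, and both of these lie in $\frakm_2$. So we can multiply the commutator by an element of $\calK'$ to bring it into $\calM[5]$. The lower bound follows from Proposition \ref{prop:A2}.
\end{proof}

\begin{remark}
The class $\zeta$ is fixed by $\calM$, and it is killed by $\kappa$, $\vartheta$ and $\nu$. We have found neither an invariant that detects it nor a relation that kills it. Deciding whether $\zeta=0$ is all that is needed to finish the computation of $\calK_{\ab}$ in large genus. \hfill $\blacksquare$
\end{remark}

\end{document}
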